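\documentclass[12pt,a4paper]{amsart}

\usepackage[margin=3cm]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\title[A BK inequality for determinantal measures]{A BK inequality for spanning trees, determinantal measures and mixed discriminants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
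Let $Z$ be a random matrix with $k$ rows and independent columns. Choose a set of $k$ columns with probability proportional to the expected squared modulus of its determinant. We prove that this random set satisfies the BK inequality for increasing events. The theorem of M\'esz\'aros on random matchings is a special case. We also obtain the BK inequality for uniform spanning trees, conjectured by Benjamini, Lyons, Peres and Schramm, and for all determinantal measures with a Hermitian kernel, which answers a question of Lyons.
\end{abstract}

\maketitle

\section{Introduction}

Fix a finite set $V$. A family $\A\subseteq 2^V$ is an \emph{increasing event} if it contains every superset of each of its members. The disjoint occurrence of two increasing events is the event
\[\A\square\B=\{P\cup Q:\ P\in\A,\ Q\in\B,\ P\cap Q=\emptyset\}.\]
We say that a random subset $X$ of $V$ has the \emph{BK property} if
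\begin{equation}\label{bk}
\PP(X\in\A\square\B)\le\PP(X\in\A)\,\PP(X\in\B)
\end{equation}
for all increasing events $\A$ and $\B$.

Let $1\le k\le|V|$. By a $k\times V$ matrix we mean a complex matrix $Z$ with $k$ rows and with columns $Z_j$ indexed by $j\in V$. We write $Z_U$ for the submatrix formed by the columns in $U$. If $Z$ is random, and the numbers $\E|\det Z_U|^2$, $|U|=k$, are finite and not all zero, then we let $Y_Z$ be a random $k$ element subset of $V$ with
\[\PP(Y_Z=U)=\frac{\E|\det Z_U|^2}{\sum_{|U'|=k}\E|\det Z_{U'}|^2}.\]

The main theorem of the paper reads as follows.

\begin{theorem}\label{main}
Suppose that the columns of $Z$ are independent and square integrable, and that $Z$ has rank $k$ with positive probability. Then both $Y_Z$ and $V\setminus Y_Z$ have the BK property.
\end{theorem}

The weights $\E|\det Z_U|^2$ in this theorem are the mixed discriminants of the matrices $\E Z_jZ_j^*$, $j\in U$, and these matrices can be arbitrary positive semidefinite matrices.

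Inequality \eqref{bk} goes back to van den Berg and Kesten \cite{bk}, who proved it for product measures. Reimer \cite{reimer} extended their result to arbitrary events. Among dependent measures, the BK property is known for random subsets of a fixed size \cite{bj}, for the antiferromagnetic Curie--Weiss model \cite{bg}, and for pivotal sampling \cite{jon}. M\'esz\'aros \cite{mes} proved it for the set $B(M)=V(M)\Delta S$, where $M$ is a random matching of a bipartite graph $G=(S,T,E)$, chosen with probability proportional to the product of its edge weights, and $V(M)$ is the set of vertices that $M$ covers. Benjamini, Lyons, Peres and Schramm \cite[Conjecture 4.6]{blps} conjectured that the uniform spanning tree has the BK property, and Lyons \cite{lyons} asked whether all determinantal measures have it. Toward this, Merkl and Rolles \cite{mr} proved \eqref{bk} to second order around product measures, and Goldman \cite{gold} proved it for events generated by single points.

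Matchings and spanning trees are covered by one consequence of Theorem~\ref{main}. Consider a multigraph in which each edge $e$ has a weight $\omega(e)>0$ and a colour from $V$. A spanning tree is \emph{rainbow} if its edges have distinct colours. Assume that such a tree exists.

\begin{corr}\label{rainbow}
Choose a rainbow spanning tree with probability proportional to the product of its edge weights. Then the set of its colours has the BK property. In particular, the uniform spanning tree of a finite connected graph has the BK property.
\end{corr}

The last sentence is the case where all edges have different colours. To recover the theorem of M\'esz\'aros, take a centre $o$ and the leaves $S$. For every $s\in S$, add an edge $os$ of colour $s$ and weight $1$. For every edge $st$ of $G$, add an edge $os$ of colour $t$ with the weight of $st$. The rainbow spanning trees of this multigraph correspond to the matchings $M$ of $G$, and the set of colours is $B(M)$.

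The next corollary answers the question of Lyons. Here we also allow $V$ to be countably infinite, so the free and wired uniform spanning forests are included.

\begin{corr}\label{det}
Let $K$ be a self-adjoint operator on $\ell^2(V)$ with $0\le K\le I$, and let $X$ be the random subset with $\PP(U\subseteq X)=\det(K_{jj'})_{j,j'\in U}$ for all finite $U$. If $V$ is finite, then $X$ has the BK property. If $V$ is infinite, then \eqref{bk} holds for all measurable increasing events, where $\A\square\B$ is the family of sets that contain two disjoint finite sets $P\in\A$ and $Q\in\B$.
\end{corr}

Theorem~\ref{main} is itself a special case of a more flexible statement. A polynomial is \emph{multiaffine} if its degree in each variable is at most one.

\begin{theorem}\label{multi}
Let $Z(x)$ be a $k\times V$ matrix depending on $x\in\C^r$, such that all its $k\times k$ minors are multiaffine polynomials of $x$. Let $Z=Z(\zeta)$, where $\zeta_1,\dots,\zeta_r$ are independent square integrable complex random variables, and assume that $Z$ has rank $k$ with positive probability. Then $Y_Z$ and $V\setminus Y_Z$ have the BK property. This remains true after conditioning on any event of positive probability of the form $\{V_+\subseteq Y_Z,\ V_-\cap Y_Z=\emptyset\}$.
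\end{theorem}

As an application, consider the symmetric exclusion process $(X_t)_{t\ge0}$ on a finite set $V$, in which the contents of the sites $j$ and $j'$ are exchanged at an arbitrary rate $q_{jj'}\ge 0$.

\begin{corr}\label{sep}
If $X_0$ is deterministic, or more generally determinantal as in Corollary~\ref{det}, then $X_t$ has the BK property for every $t\ge0$.
\end{corr}

A random subset $X$ is \emph{strongly Rayleigh} \cite{bbl} if the polynomial $\E\prod_{j\in X}x_j$ does not vanish when all the $x_j$ have positive imaginary part. The random sets in Theorem~\ref{main} are of this type, so it is natural to ask whether every strongly Rayleigh random set has the BK property. We do not settle this question. For the whole class we can prove the following, which applies for instance after deleting, or after adding, each element independently with probability $1/2$.

\begin{theorem}\label{sr}
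Let $X$, $X'$ and $R$ be independent random subsets of $V$, where $X$ and $X'$ are strongly Rayleigh and $R$ is uniform on $2^V$. Then $(X\cap R)\cup(X'\setminus R)$ has the BK property.
\end{theorem}

The proofs in \cite{bj} and \cite{mes} split the set of pairs of configurations into cubes and apply a theorem of Reimer on each cube. We do this only for Theorem~\ref{sr}. For Theorem~\ref{main}, we borrow the plan of Reimer's own proof, which is to attach linearly independent vectors to the configurations in $\A\square\B$ and to count dimensions. (Another linear algebraic proof of Reimer's lemma on the cube is presented in \cite{bdst}.) Our vectors are theta functions, and for a deterministic $Z$ the events $\A$ and $\B$ become two subspaces of a space of theta functions. After a small translation of the second subspace, their intersection is still large enough to account for $\A\square\B$. By analyticity, this persists for the translations in a finite Heisenberg group, and averaging over that group gives \eqref{bk}. The averaging step is a standard use of irreducibility; see \cite{lin} for related bounds for connected groups.

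The BK property is not preserved by mixtures in general \cite{mark}, so random matrices need a further argument. Ours is in the spirit of the localization method of Lov\'asz and Simonovits \cite{ls}. Counting matchings with randomly signed determinants is an idea of Godsil and Gutman \cite{gg}.

\section{The proofs}

\subsection{Theta functions}

Let $\Lambda=\Z[i]^k\subset\C^k$. Our Hermitian forms on $\C^k$ are linear in the first variable. We call such a form $H$ \emph{integral} if $H(\Lambda,\Lambda)\subseteq\Z[i]$, and we write $\det H$ for the determinant of its matrix in the standard basis. For $w\in\C^k$ and an entire function $f$ on $\C^k$, let
\[(T^H_wf)(z)=\exp\Big(-\pi H(z,w)-\frac\pi2H(w,w)\Big)f(z+w).\]
A direct computation gives
\begin{equation}\label{weyl}
T^H_wT^H_{w'}=e^{-\pi i\im H(w,w')}\,T^H_{w+w'},\qquad T_w^{H+H'}(ff')=(T^H_wf)(T_w^{H'}f').
\end{equation}

A \emph{semicharacter} for an integral form $H$ is a map $\chi$ from $\Lambda$ to the unit circle such that $\chi(\lambda+\lambda')=e^{\pi i\im H(\lambda,\lambda')}\chi(\lambda)\chi(\lambda')$. The corresponding space of theta functions is
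\[\Theta(H,\chi)=\{f\text{ entire}:\ T^H_\lambda f=\chi(\lambda)f\text{ for all }\lambda\in\Lambda\}.\]
By \eqref{weyl}, multiplication by a nonzero $s\in\Theta(H',\chi')$ maps $\Theta(H,\chi)$ bijectively onto the space of those $f\in\Theta(H+H',\chi\chi')$ for which $f/s$ is entire. Also by \eqref{weyl},
\begin{equation}\label{shift}
T^H_w\,\Theta(H,\chi)=\Theta(H,\chi\eta^H_w),\qquad\text{where}\quad \eta^H_w(\lambda)=e^{2\pi i\im H(w,\lambda)}.
\end{equation}

We need the classical dimension formula, see \cite[Section 3]{mum} or \cite[Section 3.2]{bl}. It is usually stated with the Pfaffian of the alternating form $\im H$ on $\Lambda$. For our lattice, the determinant of this alternating form is $(\det H)^2$.

\begin{theorem}[Frobenius]\label{frob}
If $H$ is integral and positive definite, and $\chi$ is a semicharacter for $H$, then $\dim\Theta(H,\chi)=\det H$.
\end{theorem}

For such an $H$, let
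\[\Lambda^\perp=\{w\in\C^k:\ \im H(w,\lambda)\in\Z\text{ for all }\lambda\in\Lambda\}.\]
By \eqref{shift}, the operator $T^H_w$ maps $\Theta(H,\chi)$ onto itself for every $w\in\Lambda^\perp$.

\begin{lemma}\label{average}
In the setting of Theorem~\ref{frob}, let $L$ and $L'$ be subspaces of $\Theta(H,\chi)$. Then there is a $w\in\Lambda^\perp$ such that
\[\dim(L\cap T^H_wL')\le\frac{\dim L\,\dim L'}{\det H}.\]
\end{lemma}
\begin{proof}
Put $N=\det H$ and $T_w=T_w^H$. For every entire $f$,
\[|T_wf(z)|^2e^{-\pi H(z,z)}=|f(z+w)|^2e^{-\pi H(z+w,z+w)}.\]
Hence $\|f\|^2=\int_{\C^k/\Lambda}|f(z)|^2e^{-\pi H(z,z)}\,dz$ is a well defined Hilbert space norm on $\Theta(H,\chi)$, and $T_w$ is unitary for $w\in\Lambda^\perp$.

The lattice $\Lambda^\perp$ is dual to $\Lambda$ with respect to $\im H$, so $\Lambda$ has index $N^2$ in it. Moreover, for $w\in\Lambda^\perp\setminus\Lambda$ there is a $w'\in\Lambda^\perp$ with $\im H(w,w')\notin\Z$. By \eqref{weyl}, we have $T_{w'}T_wT_{w'}^{-1}=e^{2\pi i\im H(w,w')}T_w$, so $\tr T_w=0$.

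Let $\Gamma$ be a set of representatives of $\Lambda^\perp/\Lambda$. Since $T_w^*T_{w'}$ is a multiple of $T_{w'-w}$, the $N^2$ operators $N^{-1/2}T_w$, $w\in\Gamma$, form an orthonormal basis of the space of all operators on $\Theta(H,\chi)$, with respect to the Hilbert--Schmidt inner product. For any such basis $(O_\alpha)$ and any operator $J$, we have $\sum_\alpha O_\alpha JO_\alpha^*=(\tr J)I$. Indeed, the sum does not depend on the basis, and the identity is clear for the matrix units.

Let $\Pi$ and $\Pi'$ be the orthogonal projections onto $L$ and $L'$. We obtain
\[\frac1{N^2}\sum_{w\in\Gamma}\tr(\Pi\,T_w\Pi'T_w^*)=\frac{\dim L\,\dim L'}{N}.\]
The trace of a product of two orthogonal projections is at least the dimension of the intersection of their ranges, so the lemma follows.
\end{proof}

\subsection{The case of a deterministic matrix}

For a $k\times V$ matrix $Z$ and $\F\subseteq2^V$, let
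\[\mu_Z(\F)=\sum_{|U|=k,\ U\in\F}|\det Z_U|^2,\qquad\bar\mu_Z(\F)=\sum_{|U|=k,\ V\setminus U\in\F}|\det Z_U|^2.\]
This subsection is devoted to the following statement.

\begin{prop}\label{core}
Let $\nu$ be either $\mu_Z$ or $\bar\mu_Z$. Then for all increasing events $\A$ and $\B$,
\[\nu(\A\square\B)\,\nu(2^V)\le\nu(\A)\,\nu(\B).\]
\end{prop}

Let $n=|V|$. The statement is trivial if $k=n$ or if $Z$ has rank less than $k$. Otherwise, we may assume that the rows of $Z$ are orthonormal, because row operations multiply all the minors by the same constant. Complete $Z$ to a unitary matrix by an $(n-k)\times V$ matrix $Z'$. Jacobi's identity for complementary minors gives $|\det Z_U|=|\det Z'_{V\setminus U}|$, that is, $\mu_Z=\bar\mu_{Z'}$. Thus it suffices to treat $\nu=\bar\mu_Z$ for an arbitrary $Z$. Both sides of the inequality are continuous and homogeneous of the same degree in $Z$. So we may also assume that the entries of $Z$ lie in $\Z[i]$ and that all its $k\times k$ minors are nonzero.

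Let $\X$ be the family of the $n-k$ element subsets of $V$. For $j\in V$ and $U\subseteq V$, define
\[\ell_j(z)=\sum_{a=1}^kz_aZ_{aj},\qquad H_j(z,w)=\ell_j(z)\overline{\ell_j(w)},\qquad H_U=\sum_{j\in U}H_j.\]
These Hermitian forms are integral. If $|U|\ge k$, then $H_U$ is positive definite, and the Cauchy--Binet formula gives
\begin{equation}\label{cb}
\det H_U=\det(Z_UZ_U^*)=\sum_{X\in\X,\ X\supseteq V\setminus U}\nu(\{X\}).
\end{equation}

Choose numbers $c_j\in\C$ such that no point lies in $k+1$ of the sets
\[D_j=\{z\in\C^k:\ \ell_j(z)\in c_j+\Z[i]\}.\]
Any $k+1$ of the forms $\ell_j$ are linearly dependent, so this only requires the vector $(c_j)$ to avoid countably many affine hyperplanes.

Let $\sigma$ be the Weierstrass sigma function of the lattice $\Z[i]$. It is entire, its zeros are simple and are exactly the points of $\Z[i]$, and $\sigma(u+a)=\pm e^{\pi u\bar a+\pi|a|^2/2}\sigma(u)$ for $a\in\Z[i]$. Therefore the function
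\[s_j(z)=e^{\pi\ell_j(z)\bar c_j}\,\sigma(\ell_j(z)-c_j)\]
has zero set $D_j$ and belongs to $\Theta(H_j,\chi_j)$ for some semicharacter $\chi_j$. Note that $\chi_j(\lambda)=1$ whenever $\ell_j(\lambda)=0$. We write $s_U=\prod_{j\in U}s_j$ and $\chi_U=\prod_{j\in U}\chi_j$.

Finally, fix an injective homomorphism $\xi$ from $\Lambda$ to the unit circle, and let
\[\Theta_U=\Theta(H_U,\xi\chi_U),\qquad\HH=\Theta_V.\]
By Theorem~\ref{frob} and \eqref{cb}, we have $\dim\HH=\nu(2^V)$. For $X\in\X$, the space $s_X\Theta_{V\setminus X}$ is a subspace of $\HH$ of dimension $\nu(\{X\})$.

\begin{lemma}\label{direct}
We have $\HH=\bigoplus_{X\in\X}s_X\Theta_{V\setminus X}$.
\end{lemma}
\begin{proof}
The dimensions add up to $\dim\HH$, so it is enough to show that the sum is direct. Suppose that $\sum_{X\in\X}s_Xf_X=0$ with $f_X\in\Theta_{V\setminus X}$. Fix $X$, label the elements of $V\setminus X$ by $1,\dots,k$, and put $f=f_X$. On $D_1\cap\dots\cap D_k$, the function $s_{X'}$ vanishes for every $X'\in\X$ other than $X$, while $s_X$ has no zeros there. So $f$ vanishes on $D_1\cap\dots\cap D_k$.

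We claim that if $f$ vanishes on $D_j\cap\dots\cap D_k$, then it vanishes on $D_{j+1}\cap\dots\cap D_k$. For $j=k$, the latter set is understood to be $\C^k$, so the claim gives $f=0$.

Let $z\in D_{j+1}\cap\dots\cap D_k$. Take $e\in\C^k$ with $\ell_j(e)=1$ and $\ell_{j'}(e)=0$ for the other $j'\in\{1,\dots,k\}$. By Cramer's rule, $qe\in\Lambda$ for some positive integer $q$. The function
\[g(t)=\frac{f(z+te)}{s_j(z+te)},\qquad t\in\C,\]
is entire, because the zeros of the denominator are simple, and at each of them we have $z+te\in D_j\cap\dots\cap D_k$. If $\lambda=aqe$ with $a\in\Z[i]$, then $H_{V\setminus X}(\cdot,\lambda)=H_j(\cdot,\lambda)$ and $\chi_{V\setminus X}(\lambda)=\chi_j(\lambda)$. Hence
\[g(t+aq)=\xi(aqe)\,g(t).\]
So $|g|$ is doubly periodic, and $g$ is constant by Liouville's theorem. As $\xi(qe)\ne1$, this constant is $0$. Thus $f(z)=g(0)s_j(z)=0$.
\end{proof}

Next we let some of the factors $s_j$ move. For disjoint sets $P,Q\subseteq V$ with $|P\cup Q|\le n-k$ and for $w\in\C^k$, define
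\[W_{P,Q}(w)=\Big\{f\in\HH:\ \frac{f(z)}{s_P(z)\,s_Q(z+w)}\text{ is an entire function of }z\Big\}.\]
This space can only become smaller when $P$ or $Q$ is enlarged. We say that a family of subspaces of $\HH$ indexed by $w\in\C^k$ \emph{has an analytic basis} if the subspaces have bases whose coordinates, in a fixed basis of $\HH$, are real analytic functions of $w$ on all of $\C^k$.

\begin{lemma}\label{move}
The family $W_{P,Q}(w)$ has an analytic basis, and for every $w$,
\[\dim W_{P,Q}(w)=\sum_{X\in\X,\ X\supseteq P\cup Q}\nu(\{X\}).\]
\end{lemma}
\begin{proof}
Let $U=V\setminus(P\cup Q)$. As $H_U$ is positive definite, there is a unique $w'\in\C^k$ with $H_U(w',\cdot)=-H_Q(w,\cdot)$, and $w'$ depends linearly on $w$. Then $\eta^{H_U}_{w'}\eta^{H_Q}_w=1$. The function $s=s_P\cdot T_w^{H_Q}s_Q$ differs from $s_P(z)s_Q(z+w)$ by a nowhere vanishing entire factor, and by \eqref{shift} it lies in $\Theta(H_{P\cup Q},\chi_{P\cup Q}\eta_w^{H_Q})$. Using \eqref{shift} again, we get
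\[W_{P,Q}(w)=s\cdot\Theta\big(H_U,\xi\chi_U\eta^{H_U}_{w'}\big)=s_P\cdot T_w^{H_Q}s_Q\cdot T^{H_U}_{w'}\Theta_U.\]
Thus a fixed basis of $\Theta_U$ gives a basis of $W_{P,Q}(w)$, and the dimension is given by Theorem~\ref{frob} and \eqref{cb}. The values of these basis functions at any fixed point are real analytic in $w$. Since point evaluations span the dual of $\HH$, so are their coordinates.
\end{proof}

For $X\in\X$ and $\F\subseteq 2^V$, let
\[G_X(w)=W_{\emptyset,X}(w),\qquad G_\F(w)=\sum_{X\in\F\cap\X}G_X(w).\]
Note that $G_X(0)=s_X\Theta_{V\setminus X}$. By Lemmas \ref{direct} and \ref{move} and by continuity, there is a neighbourhood $\Omega$ of $0$ such that $\HH=\bigoplus_{X\in\X}G_X(w)$ for all $w\in\Omega$. For these $w$ we have $\dim G_\F(w)=\nu(\F)$, and
\begin{equation}\label{span}
W_{\emptyset,Q}(w)=\bigoplus_{X\in\X,\ X\supseteq Q}G_X(w).
\end{equation}
Indeed, the right side of \eqref{span} is contained in the left side, and the dimensions agree.

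\begin{lemma}\label{all}
For every $w\in\C^k$, we have
\[\dim\big(G_\A(0)+G_\B(w)\big)\le\nu(\A)+\nu(\B)-\nu(\A\square\B).\]
\end{lemma}
\begin{proof}
For each $X\in(\A\square\B)\cap\X$, fix a partition of $X$ into sets $P\in\A$ and $Q\in\B$, and put $L_X(w)=W_{P,Q}(w)$. Since $\A$ and $\B$ are increasing, \eqref{span} shows that for $w\in\Omega$,
\[L_X(w)\subseteq W_{\emptyset,P}(0)\cap W_{\emptyset,Q}(w)\subseteq G_\A(0)\cap G_\B(w).\]
We have $L_X(0)=G_X(0)$. So by Lemmas \ref{direct} and \ref{move}, the sum of the spaces $L_X(w)$ is direct for all $w$ close to $0$. For such $w$ we obtain
\[\dim\big(G_\A(0)\cap G_\B(w)\big)\ge\nu(\A\square\B),\]
which gives the stated inequality in a neighbourhood of $0$.

Now form a matrix whose columns are the analytic bases of the spaces $G_X(0)$ for $X\in\A\cap\X$ and $G_X(w)$ for $X\in\B\cap\X$. Its rank is $\dim(G_\A(0)+G_\B(w))$. Its minors of order greater than $\nu(\A)+\nu(\B)-\nu(\A\square\B)$ are real analytic functions on $\C^k$ that vanish near $0$. Hence they vanish everywhere.
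\end{proof}

We can now finish the proof of Proposition~\ref{core}. Let $\Lambda^\perp$ be the lattice associated with $H_V$, let $w\in\Lambda^\perp$, and write $T_w=T_w^{H_V}$. The operator $T_w$ maps $\HH$ onto itself, and $T_wf$ is $f(z+w)$ times a nowhere vanishing entire function. Therefore $G_X(w)=T_wG_X(0)$ for all $X\in\X$. Hence $G_\B(w)=T_wG_\B(0)$, and this space has dimension $\nu(\B)$. Lemma~\ref{all} now gives
\[\nu(\A\square\B)\le\dim\big(G_\A(0)\cap T_wG_\B(0)\big)\qquad\text{for every }w\in\Lambda^\perp.\]
By Lemma~\ref{average}, there is a $w\in\Lambda^\perp$ for which the right side is at most $\nu(\A)\nu(\B)/\nu(2^V)$. This proves Proposition~\ref{core}.

\subsection{The proof of Theorem \ref{multi}}

We start with two simple observations. The BK property is preserved by limits in distribution. It also passes from $X$ to $X\cap V'$ for any $V'\subseteq V$, as one sees by applying \eqref{bk} to events that depend only on $V'$.

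\begin{lemma}\label{local}
Let $\phi,\psi:\C^r\to\mathbb R$ be real linear combinations of functions of the form $|p|^2$, where $p$ is a multiaffine polynomial. If $\zeta_1,\dots,\zeta_r$ are independent and square integrable, then there is an $x\in\C^r$ such that
\[\phi(x)=\E\phi(\zeta)\qquad\text{and}\qquad\psi(x)\ge\E\psi(\zeta).\]
\end{lemma}
\begin{proof}
First let $r=1$. Put $t_0=\E\zeta_1$ and $\rho=(\E|\zeta_1-t_0|^2)^{1/2}$. We can write
\[\phi(t_0+t)=\alpha|t|^2+\re(\beta t)+\gamma\]
with $\alpha,\gamma\in\mathbb R$ and $\beta\in\C$, and then $\E\phi(\zeta)=\alpha\rho^2+\gamma$. Choose $u\in\C$ with $|u|=1$ and $\re(\beta u)=0$. At both of the points $t_0\pm\rho u$, the value of $\phi$ is $\E\phi(\zeta)$. The function $\psi$ has the same form as $\phi$, so its average over these two points is $\E\psi(\zeta)$. Thus one of the two points works.

For $r>1$, the functions $t\mapsto\E\phi(t,\zeta_2,\dots,\zeta_r)$ and $t\mapsto\E\psi(t,\zeta_2,\dots,\zeta_r)$ again have the form above. Choose $x_1$ by applying the previous argument to them, and then apply induction to $\phi(x_1,\cdot)$ and $\psi(x_1,\cdot)$.
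\end{proof}

Let $X=Y_Z$ and $\nu_x=\mu_{Z(x)}$, or let $X=V\setminus Y_Z$ and $\nu_x=\bar\mu_{Z(x)}$. In both cases, $\PP(X\in\F)=\E\nu_\zeta(\F)/\E\nu_\zeta(2^V)$. Put $a=\PP(X\in\A)$ and
\[\phi(x)=\nu_x(\A)-a\,\nu_x(2^V),\qquad\psi(x)=\nu_x(\A\square\B)-a\,\nu_x(\B).\]
Then $\E\phi(\zeta)=0$, so Lemma~\ref{local} provides an $x$ with $\phi(x)=0$ and $\psi(x)\ge\E\psi(\zeta)$. If $\nu_x(2^V)=0$, then $\psi(x)=0$. Otherwise $a=\nu_x(\A)/\nu_x(2^V)$, and Proposition~\ref{core} gives $\psi(x)\le0$. Hence $\E\psi(\zeta)\le0$, which is \eqref{bk}.

For the conditional statement, multiply the columns in $V_-$ by $0$ and the columns in $V_+$ by $t>0$. The minors remain multiaffine. As $t\to\infty$, the law of the resulting random set converges to the conditional law of $Y_Z$.

\subsection{The proof of Theorem \ref{main}}

Let $M_j=\E Z_jZ_j^*$, and order $V$ linearly. Expanding the determinant and using independence, we get
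\[\E|\det Z_U|^2=\sum_{\kappa,\kappa'}\sgn(\kappa)\sgn(\kappa')\prod_{j\in U}(M_j)_{\kappa(j)\kappa'(j)},\]
where $\kappa$ and $\kappa'$ run over the bijections from $U$ to $\{1,\dots,k\}$. So the law of $Y_Z$ depends only on the matrices $M_j$. We may therefore replace the column $Z_j$ with
\[M_j^{1/2}(\zeta_{j1},\dots,\zeta_{jk})^{\mathsf T},\]
where all the $\zeta_{ja}$ are independent uniform signs. The minors of the new matrix are multiaffine in the $\zeta_{ja}$, so Theorem~\ref{multi} applies.

\subsection{The proof of Corollary \ref{rainbow}}

Suppose that the multigraph has $k+1\ge 2$ vertices. Orient its edges, delete one row of the signed incidence matrix, and let $b_e\in\Z^k$ be the column of the edge $e$. The determinant of $k$ of these columns is $\pm1$ if the edges form a spanning tree, and $0$ otherwise. With independent uniform signs $\zeta_e$, let
\[Z_j=\sum_{e\text{ of colour }j}\sqrt{\omega(e)}\,\zeta_e\,b_e.\]
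These columns are independent, and
\[\det Z_U=\sum_{F}\pm\prod_{e\in F}\sqrt{\omega(e)}\,\zeta_e,\]
where $F$ runs over the rainbow spanning trees with colour set $U$. Different products of the signs are orthogonal, so $\E|\det Z_U|^2$ is the total weight of these trees. Thus the random set of colours is distributed as $Y_Z$, and we can apply Theorem~\ref{main}.

\subsection{The proof of Corollary \ref{det}}\label{detproof}

Let $V$ be finite, and consider the matrix
\[Z=\big(K^{1/2}\quad(I-K)^{1/2}\big),\]
whose columns are indexed by $V$ and by a disjoint copy of $V$. Its rows are orthonormal, so $Y_Z$ is determinantal with the projection kernel $Z^*Z$, see \cite{lyons}. The upper left block of $Z^*Z$ is $K$. Hence $X$ has the law of $Y_Z\cap V$, which has the BK property by Theorem~\ref{main}.

If $V$ is infinite, exhaust it by finite sets $V_1\subseteq V_2\subseteq\dots$, and let $\A_m=\A\cap2^{V_m}$ and $\B_m=\B\cap2^{V_m}$. The set $X\cap V_m$ is determinantal, and its kernel is the compression of $K$. So
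\[\PP(X\cap V_m\in\A_m\square\B_m)\le\PP(X\cap V_m\in\A_m)\,\PP(X\cap V_m\in\B_m)\le\PP(X\in\A)\,\PP(X\in\B).\]
The events on the left increase to $\{X\in\A\square\B\}$.

\subsection{The proof of Corollary \ref{sep}}

A deterministic set is determinantal with a diagonal kernel. By adding sites that take part in no exchanges, as in Subsection~\ref{detproof}, we may assume that $X_0=Y_Z$ for a deterministic matrix $Z$. By the Lie--Trotter product formula, the law of $X_t$ is a limit of laws obtained from that of $X_0$ by finitely many steps of the following kind: apply a given transposition $\tau=(j\,j')$ with a given probability $\theta$. It is enough to show that such a step preserves the class of laws described in Theorem~\ref{multi}.

Let $Z$ be as in Theorem~\ref{multi}, and let $\varepsilon$ be a new independent uniform sign. Obtain $Z'$ by replacing the columns $j$ and $j'$ with
\[Z_j'=\sqrt{1-\theta}\,\varepsilon Z_j+\sqrt\theta\,Z_{j'},\qquad Z'_{j'}=-\sqrt\theta\,\varepsilon Z_j+\sqrt{1-\theta}\,Z_{j'}.\]
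If $U$ contains neither $j$ nor $j'$, then $\det Z'_U=\det Z_U$. If it contains both, then $\det Z'_U=\varepsilon\det Z_U$. If it contains exactly one, then $\det Z'_U$ is a sum of the two terms $\pm\sqrt{1-\theta}\det Z_U$ and $\pm\sqrt\theta\det Z_{\tau(U)}$, with exactly one of them multiplied by $\varepsilon$. These formulas hold for every complex value of $\varepsilon$, so the minors remain multiaffine. In all three cases,
\[\E|\det Z'_U|^2=(1-\theta)\,\E|\det Z_U|^2+\theta\,\E|\det Z_{\tau(U)}|^2,\]
as required.

\subsection{The proof of Theorem \ref{sr}}

We use two results of Borcea, Br\"and\'en and Liggett \cite{bbl}. The strongly Rayleigh property is preserved when a given transposition of the ground set is applied with a given probability. Furthermore, under a strongly Rayleigh measure, increasing events that depend on disjoint sets are nonpositively correlated. We also use the following inequality of Reimer \cite{reimer}, see also \cite{bj,mes}: if $J$ is a finite set and $\A',\B'\subseteq2^J$ are increasing, then
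\begin{equation}\label{reimer}
|\A'\square\B'|\le|\{U\in\A':\ J\setminus U\in\B'\}|.
\end{equation}

Let
\[X_1=(X\cap R)\cup(X'\setminus R),\qquad X_2=(X'\cap R)\cup(X\setminus R).\]
These two sets have the same law. Regard the pairs $(X,X')$ and $(X_1,X_2)$ as subsets of $V\times\{1,2\}$. The first pair is strongly Rayleigh, because its generating polynomial is a product. The second one is obtained from it by exchanging $(j,1)$ and $(j,2)$ with probability $1/2$, independently for each $j$. So it is strongly Rayleigh too, and
\begin{equation}\label{na}
\PP(X_1\in\A,\ X_2\in\B)\le\PP(X_1\in\A)\,\PP(X_1\in\B).
\end{equation}

Now condition on $X$ and $X'$, and put $C=X\cap X'$ and $J=X\Delta X'$. Then $X_1=C\cup U$ and $X_2=C\cup(J\setminus U)$, where $U$ is uniform on $2^J$. Let
\[\A'=\{P\subseteq J:\ C\cup P\in\A\},\qquad\B'=\{Q\subseteq J:\ C\cup Q\in\B\}.\]
If $X_1\in\A\square\B$, then intersecting the two disjoint parts of $X_1$ with $J$ shows that $U\in\A'\square\B'$. Applying \eqref{reimer} and averaging over $X$ and $X'$, we get
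\[\PP(X_1\in\A\square\B)\le\PP(X_1\in\A,\ X_2\in\B).\]
Together with \eqref{na}, this proves the theorem.

\end{document}
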